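\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\pf}{\noindent{\em Proof.}\ }
\newcommand{\qed}{\hfill $\Box$\medskip}
\newcommand{\sect}[1]{\bigskip\begin{center}{\large #1}\end{center}}
\newcommand{\para}[1]{\medskip\noindent{\bf #1}\ }

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_{\ell}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

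\title{Zero-cycles and Severi varieties on K3 surfaces\\ of finite height}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a smooth projective surface with $\rho<b_2$ in characteristic $p$.
We prove Mumford's bound for $X$: a family of rationally equivalent effective
zero-cycles of degree $N$ has dimension at most $N$. We also prove Voisin's
inequality for non-supersingular reductions of hyperk\"ahler varieties.
It follows that on a K3 surface of finite height, curves of geometric genus $g$
move in dimension exactly $g$, whatever their singularities, and lift to
characteristic zero without change of genus. At an immersed ordinary curve,
the local moduli space is naturally a $p$-divisible formal group, isomorphic to
the $g$-th power of the formal Brauer group.
\end{abstract}

\sect{1. Introduction}

In what follows $k$ is an algebraically closed field of characteristic $p>0$.
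The prime $2$ is allowed. We fix an algebraically closed extension $\Omega$ of $k$
of infinite transcendence degree, and a prime $\ell\neq p$. For a variety $Y$
over $k$ we write $H^i(Y)$ for $H^i_{et}(Y,\Ql)$, usually without Tate twists.
Chow groups have rational coefficients.

\medskip
Consider a K3 surface $X$ over $k$ whose formal Brauer group $\Phi$ has finite
height $h$. Then $\rho(X)\leq 22-2h<b_2(X)$ (\cite{Artin}, Thm.(0.1)).
Let $\Gamma\subset X$ be an integral curve and let $f:C\to X$ be its normalization,
with $C$ of genus $g$. The deformations of the pair $(C,f)$ form a formal
scheme $\DD$. It describes, near $\Gamma$, the {\em Severi variety} of integral curves
of geometric genus $g$ in the linear system $|\Gamma|$.

\medskip
In characteristic zero $\DD$ has dimension $g$. The usual proof differentiates a
family of curves at a general point \cite{AC}. In characteristic $p$ this proof
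breaks down, because singularities can move inseparably, as in $y^2=x^p+t$.
The statement itself fails for supersingular surfaces: Zou \cite{Zou} has recently
shown that those of Artin invariant at most nine are unirational.
For surfaces of finite height, the case $g=0$ is a theorem of Shioda \cite{Shioda}.
For general $g$, Chen, Gounelas and Liedtke prove the bound when the
singularities are mild, and otherwise keep it as a hypothesis
(\cite{CGL}, Thm.B and \S 2.3).

\medskip
We determine the dimension of $\DD$ with no condition on the singularities,
and describe its structure. The dimension is obtained from a general theorem
on zero-cycles. The results are as follows.

\medskip
(I) {\em Let $S$ be any smooth projective surface with $\rho(S)<b_2(S)$.
If points $x_1,\dots,x_N\in S(\Omega)$ satisfy a relation $\sum a_i[x_i]=0$ in
$\CH_0(S_\Omega)$ with all $a_i\neq0$, then $\trdeg_k k(x_1,\dots,x_N)\leq N$.
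Curves of geometric genus $g$ on $S$ move in dimension at most $g$}
(\S 2.3, \S 3.1).

\medskip
(II) {\em Let $M$ be a non-supersingular good reduction of a hyperk\"ahler variety.
A subvariety of $M$ of codimension $c$ cannot be swept out by constant cycle
subvarieties of dimension greater than $c$. In particular $M$ is not uniruled}
(\S 2.4).

\medskip
(III) {\em Over any deformation of $X$ to which $\OO(\Gamma)$ extends, in equal or
mixed characteristic, $\DD$ is a flat complete intersection of relative
dimension $g$} (\S 3.3).

\medskip
(IV) {\em If $f$ is unramified and $C$ is ordinary, then over $k$ there is a natural
isomorphism $\DD\simeq\Hom(H^1_{et}(C,\ZZ_p),\Phi)$. Thus $\DD$ is a $p$-divisible
formal group of dimension $g$ and height $gh$} (\S 4.2).

\medskip
Over the complex numbers, the bound on zero-cycles in (I) goes back to Mumford
\cite{Mumford} and Roitman \cite{Roitman}, and (II) is due to Voisin \cite{Voisin}.
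These authors show that a holomorphic two-form vanishes along a family, and then
bound the tangent spaces of the family. In characteristic $p$ this method cannot
succeed without further input, since supersingular K3 surfaces carry two-forms too.
Bloch replaced the two-form by a transcendental $\ell$-adic class and obtained the
qualitative part of Mumford's theorem: $\CH_0$ is infinite dimensional when
$\rho<b_2$ (\cite{Bloch}, Appendix to Lecture 1). We follow Bloch and Srinivas
\cite{BS} to show that such a class vanishes along the family. The new step replaces
the tangent space argument. We add a transcendental class to an ample class so that
the sum is nilpotent of small order. Along the family the ample class and the
nilpotent class coincide, and this bounds the dimension.

\medskip
Statement (IV) was suggested by the work of Yu \cite{Yu}. He put a $p$-divisible
group structure on the space of deformations of $X$ with constant enlarged formal
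Brauer group, and expected similar structures on the leaves of other moduli spaces.
Statement (IV) provides one for curves on a fixed K3 surface. Its construction is
in the spirit of Artin and Mazur \cite{AM} and of Nygaard and Ogus \cite{NO}.

\sect{2. Zero-cycles}

\para{2.1.} Transcendental classes.

\medskip
For a smooth projective variety $M$ over $k$, put
\[ T(M)=\{\alpha\in H^2(M) : \alpha\cdot\gamma=0
   \text{ for every curve } \gamma\subset M\}. \]
By the projection formula these spaces are preserved by pull-back. A numerically
trivial divisor is torsion in $\NS(M)$ by Matsusaka's theorem, so $T(M)$ meets the
$\Ql$-span of the divisor classes only in zero. If $M$ is a surface, $T(M)$ is the
orthogonal complement of $\NS(M)$. It then has dimension $b_2-\rho$, and the cup
product is non-degenerate on it.

\para{Lemma.}
{\em Let $Y$ be a smooth projective variety with generic point $\eta$, let
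$g_1,\dots,g_N:Y\to M$ be morphisms, and let $a_i\in\ZZ$. Suppose that the class
$\sum a_i[g_i(\eta)]\in\CH_0(M_{k(Y)})$ comes from a class $c\in\CH_0(M)$. Then
\[ \sum a_i\, g_i^*\alpha=0\quad\text{in }H^2(Y) \]
for all $\alpha\in T(M)$.}

\medskip
\pf
Put $\beta=\sum a_ig_i^*\alpha$, and let $Z$ be the cycle
$\sum a_i\,{\rm graph}(g_i)-Y\times c$ on $Y\times M$. As $[c]\cup\alpha=0$ for
degree reasons, we have
\[ \beta={\rm pr}_{Y*}\big([Z]\cup{\rm pr}_M^*\alpha\big). \]
By assumption $Z$ is rationally equivalent to zero on $U\times M$ for some dense
open $U\subset Y$. Hence $\beta|_U=0$. By purity, the kernel of $H^2(Y)\to H^2(U)$
is spanned by divisor classes. But $\beta$ also lies in $T(Y)$, so $\beta=0$.
\qed

\para{2.2.} Nilpotent classes.

\medskip
Let $n\geq1$. We consider pairs consisting of an ample class $\theta$ on $M$ and a
class $\alpha\in T(M)$ such that
\[ (\theta+\alpha)^{n+1}=(\theta-\alpha)^{n+1}=0\quad\text{in }H^{2n+2}(M).
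   \tag{$*_n$} \]

\para{Lemma.}
{\em Assume $(*_n)$. Let $Y$ be a smooth projective variety and
$g=(g_1,\dots,g_N):Y\to M^N$ a morphism. If $\sum a_ig_i^*\alpha=0$ for some
non-zero integers $a_1,\dots,a_N$, then $\dim g(Y)\leq nN$.}

\medskip
\pf
Let $\epsilon_i$ be the sign of $a_i$. On $M^N$ consider the classes
\[ \Theta=\sum |a_i|\,{\rm pr}_i^*\theta,\qquad
   \Xi=\sum |a_i|\,{\rm pr}_i^*(\theta+\epsilon_i\alpha). \]
In each monomial of the expansion of $\Xi^{nN+1}$, one of the $N$ summands occurs
at least $n+1$ times. So $\Xi^{nN+1}=0$. The hypothesis says that
$g^*\Xi=g^*\Theta$, and therefore $(g^*\Theta)^{nN+1}=0$.

On the other hand $\Theta$ is ample. If $d=\dim g(Y)$ and $A$ is an ample class
on $Y$, then $(g^*\Theta)^d\cdot A^{\dim Y-d}>0$. Thus $(g^*\Theta)^d\neq0$, and
$d\leq nN$.
\qed

\para{Proposition.}
{\em Suppose that $M$ has a pair satisfying $(*_n)$. Let $x_1,\dots,x_N\in M(\Omega)$
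and let $a_1,\dots,a_N$ be non-zero integers. If the class $\sum a_i[x_i]$ lies in
the image of $\CH_0(M)\to\CH_0(M_\Omega)$, then
\[ \trdeg_k k(x_1,\dots,x_N)\leq nN. \]}

\pf
The points and the rational equivalence are defined over a subfield $K\subset\Omega$
finitely generated over $k$. Choose a projective model of $K$ on which the $x_i$
extend to morphisms to $M$, and a smooth projective alteration $Y$ of it \cite{dJ}.
We obtain $g:Y\to M^N$ with $\dim g(Y)=\trdeg_k k(x_1,\dots,x_N)$. Now apply the
two lemmas.
\qed

\para{2.3.} Surfaces.

\para{Theorem.}
{\em Let $S$ be a smooth projective surface over $k$ with $\rho(S)<b_2(S)$.

(a) Let $x_1,\dots,x_N\in S(\Omega)$ and let $a_1,\dots,a_N$ be non-zero integers.
If $\sum a_i[x_i]$ comes from $\CH_0(S)$, then $\trdeg_k k(x_1,\dots,x_N)\leq N$.

(b) A subvariety of $\Sym^NS_\Omega$ whose $\Omega$-points all have the same class in
$\CH_0(S_\Omega)$ has dimension at most $N$.

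(c) No symmetric power $\Sym^NS$ is uniruled.}

\medskip
\pf
Let $\theta$ be ample. The space $T(S)$ is non-zero and non-degenerate, and $\Ql$ is
algebraically closed. So there is $\alpha\in T(S)$ with $\alpha^2=-\theta^2$.
Since $\alpha\cdot\theta=0$, we get $(\theta\pm\alpha)^2=0$. This is $(*_1)$, and
(a) follows from \S 2.2.

For (b), let the subvariety have dimension $d$. Take two independent generic
points $\sum x_i$ and $\sum y_i$ of it, over a finitely generated field of definition.
Applying (a) to the relation $\sum[x_i]-\sum[y_i]=0$ gives $2d\leq2N$.

For (c), suppose that $\varphi:\PP^1\times B\dashrightarrow\Sym^NS$ is dominant
and generically finite. Let $(s,s',b)$ be a generic $\Omega$-point of
$\PP^1\times\PP^1\times B$. The cycles $\varphi(s,b)$ and $\varphi(s',b)$ are
rationally equivalent, and their $2N$ points generate a field of transcendence
degree $2N+1$. This contradicts (a).
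\qed

\para{2.4.} Hyperk\"ahler varieties.

\medskip
Let $M$ be the closed fiber of a smooth projective scheme over a discrete valuation
ring of characteristic zero, whose geometric generic fiber is an irreducible
symplectic variety of dimension $2n$. We assume that $M$ is {\em not supersingular},
meaning that $H^2_{cris}(M)\otimes\QQ$ has a slope different from $1$.
The Hilbert schemes of points of a K3 surface of finite height are examples.
For the supersingular case see \cite{FL}.

\para{Lemma.}
{\em The variety $M$ has a pair satisfying $(*_n)$.}

\medskip
\pf
Let $\theta$ be the specialization of a relatively ample class. By smooth and proper
base change, and after choosing an isomorphism $\Ql\simeq\mathbb{C}$, the ring
$H^*(M)$ is the cohomology ring of a complex hyperk\"ahler manifold. Hence
there are a quadratic form $q$ on $H^2(M)$ and a constant $c\neq0$ such that
\[ \int_M\beta^{2n}=c\,q(\beta)^n,\qquad\text{and}\qquad
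   \beta^{n+1}=0\ \text{ if }\ q(\beta)=0. \]
These are the theorems of Fujiki and Verbitsky (see \cite{Bogomolov} and
\cite{GHJ}, \S\S 23, 24). Also the form
$\langle\beta,\beta'\rangle=\int\beta\beta'\theta^{2n-2}$ is non-degenerate, by the
hard Lefschetz theorem.

We first find $\alpha\in T(M)$ with $\langle\alpha,\alpha\rangle\neq0$.
Spread $(M,\theta)$ out to a smooth projective family over a smooth integral
$\FF_p$-scheme $B$, whose function field $k_0$ is a subfield of $k$. The Newton
polygon in degree two is constant on a dense open subset of $B$ \cite{Crew}.
Let $\phi\in\pi_1(B)$ be a Frobenius element at a closed point of this subset.
By \cite{KM}, some eigenvalue of $\phi$ on $H^2(M)(1)$ is not a root of unity.
Let $V\neq0$ be the sum of the generalized eigenspaces for all such eigenvalues.
As $\phi$ preserves $\langle\ ,\ \rangle$, this form is non-degenerate on $V$.
Every curve on $M$ is algebraically equivalent to a cycle defined over a finite
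extension of $k_0$, so its class is fixed by some power $\phi^m$, $m\geq1$.
Since $\phi^m-1$ is invertible on $V$, that class is orthogonal to $V$.
Thus $V\subset T(M)$, and we can choose $\alpha$ in $V$.

Now compare coefficients in $\int(\theta+t\alpha)^{2n}=c\,q(\theta+t\alpha)^n$.
The constant term gives $q(\theta)\neq0$. The class $\theta^{2n-1}$ is that of a
one-cycle, so $\int\theta^{2n-1}\alpha=0$, and the linear term shows that $\alpha$
and $\theta$ are $q$-orthogonal. The quadratic term then gives $q(\alpha)\neq0$.
Rescale $\alpha$ so that $q(\alpha)=-q(\theta)$. Then $q(\theta\pm\alpha)=0$, whence
$(\theta\pm\alpha)^{n+1}=0$.
\qed

A subvariety of $M_\Omega$ is a {\em constant cycle subvariety} if all its
$\Omega$-points have the same class in $\CH_0(M_\Omega)$. Rationally chain connected
subvarieties have this property.

\para{Theorem.}
{\em If $x,y\in M(\Omega)$ are rationally equivalent, then $\trdeg_k k(x,y)\leq2n$.
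Consequently:

(a) Constant cycle subvarieties have dimension at most $n$.

(b) If a generic $\Omega$-point of a subvariety $Z\subset M$ of codimension $c$ lies
on a constant cycle subvariety of dimension $r$, then $r\leq c$. In particular $M$ is
not uniruled.

(c) Consider an irreducible family of rational curves on $M$, such that only finitely
many members pass through two general points of a general member. Its dimension is at
most $2n-2$.}

\medskip
\pf
The first assertion is the Proposition of \S 2.2 for the relation $[x]-[y]=0$.
For (a), take for $x,y$ two independent generic points of the subvariety.
For (b), take for $x$ the generic point of $Z$, and for $y$ a generic point of the
constant cycle subvariety over a field of definition containing $k(x)$. Then
$(2n-c)+r\leq2n$. For (c), take two independent generic points of the generic
member. They generate a field of transcendence degree $d+2$, where $d$ is the dimension
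of the family.
\qed

\sect{3. Dimension and flatness of $\DD$}

\para{3.1.} The upper bound.

\medskip
Let $S$ be a smooth projective surface over $k$ and $\Gamma$ an effective divisor on
$S_\Omega$. Let $K_\Gamma\subset\Omega$ be the algebraic closure of the residue field
of its point in the Hilbert scheme of $S$, and put $d(\Gamma)=\trdeg_kK_\Gamma$.
Thus the generic member of an irreducible $d$-dimensional subvariety of the Hilbert
scheme has $d(\Gamma)=d$.

\para{Theorem.}
{\em Assume $\rho(S)<b_2(S)$. If $\Gamma\subset S_\Omega$ is an integral curve of
geometric genus $g$, then $d(\Gamma)\leq g$. In other words, every family of integral
curves of geometric genus $g$ on $S$ has dimension at most $g$.}

\medskip
\pf
The curve $\Gamma$ and its normalization $f:C\to S_\Omega$ are defined over
$K=K_\Gamma$. Fix $N>\max(2g,\Gamma^2)$, and let $P_1,\dots,P_N\in C(\Omega)$ be
independent generic points over $K$. Put $x_i=f(P_i)$ and $x=(x_1,\dots,x_N)$.

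We claim that $K$ is algebraic over $k(x)$. Let $\tau$ be an automorphism of $\Omega$
over $k(x)$. Since $\NS(S_\Omega)=\NS(S)$, we have $\tau\Gamma\cdot\Gamma=\Gamma^2<N$.
But the integral curves $\tau\Gamma$ and $\Gamma$ share the $N$ distinct points $x_i$.
So $\tau\Gamma=\Gamma$ for every $\tau$, which proves the claim.

The linear system $|\sum P_i|$ on $C$ has dimension $N-g$. Let $\sum Q_i$ be a generic
member of it over $K(P_1,\dots,P_N)$, and put $y_i=f(Q_i)$. By the claim, and because
$f$ is finite,
\[ \trdeg_k k(x,y)=\trdeg_kK(x,y)=d(\Gamma)+N+(N-g). \]
We also have $\sum[x_i]-\sum[y_i]=0$ in $\CH_0(S_\Omega)$. By \S 2.3 this
transcendence degree is at most $2N$.
\qed

For a K3 surface this gives the $\delta$-regularity, in the sense of Ng\^o
(\cite{Ngo}, \S 7.1), of the relative Jacobian over a complete linear system.

\para{Corollary.}
{\em Let $L$ be an ample line bundle on a K3 surface of finite height. The locus of
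divisors $\Gamma\in|L|$ for which the affine part of $\Pic^0(\Gamma)$ has dimension at
least $\delta$ has codimension at least $\delta$.}

\medskip
\pf
We have $\dim\Pic^0(\Gamma)=1+L^2/2=\dim|L|$ for every $\Gamma$. The abelian part of
$\Pic^0(\Gamma)$ has dimension $\sum g_i$, where the $g_i$ are the geometric genera of
the reduced components $\Gamma_i$ of $\Gamma$. At a generic point of the locus,
$d(\Gamma)\leq\sum d(\Gamma_i)\leq\sum g_i\leq\dim|L|-\delta$.
\qed

\para{3.2.} Obstructions.

\medskip
We return to $f:C\to\Gamma\subset X$ as in \S 1, and put $L=\OO_X(\Gamma)$. As
$\Gamma$ is integral, $H^1(X,L)=H^2(X,L)=0$. Hence the boundary map
\[ \partial:H^1(\Gamma,\OO_\Gamma(\Gamma))\to H^2(X,\OO_X) \]
is an isomorphism of one-dimensional spaces.

Let $\Lambda$ be a complete noetherian local ring with residue field $k$, and $\fX$
a formal deformation of $X$ over $\Lambda$ to which $L$ extends. For an artinian
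local $\Lambda$-algebra $(R,\fm)$ with residue field $k$, write $X_R$ for the induced
deformation. Let $\DD(R)$ be the set of isomorphism classes of deformations
$f_R:C_R\to X_R$ of $f$, with $C_R$ smooth over $R$.

Since $f$ is birational onto its image, $T_C\to f^*T_X$ is injective. Its cokernel
$\NN$ may have torsion, and
\[ \chi(\NN)=(2-2g)-(3-3g)=g-1. \]
Let $R'\to R$ be a small extension with kernel $J$. Over an affine open $V\subset C$
the curve lifts, uniquely up to the automorphism group $T_C(V)\otimes J$, and the
lifts of the map form a torsor under $f^*T_X(V)\otimes J$. So the lifts of $f_R|_V$
have no non-trivial automorphisms, and their classes form a torsor under
$\NN(V)\otimes J$. It follows that $\DD$ is pro-representable with tangent space
$H^0(C,\NN)$, and that the obstruction to lifting $f_R$ lies in $H^1(C,\NN)\otimes J$.

A deformation $f_R$ determines a relative Cartier divisor $\dv(f_R)\subset X_R$ lifting
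$\Gamma$. Indeed $f_{R*}\OO_{C_R}$ is $R$-flat and its reduction has projective
dimension one. So it is locally the cokernel of a square matrix, and $\dv(f_R)$ is
defined by the determinant.

Where $f$ is an embedding, $\NN$ is the normal bundle $\OO_\Gamma(\Gamma)$.
This identification extends to a homomorphism
\[ \mu:f_*\NN\to\OO_\Gamma(\Gamma) \]
with the following property:
\begin{equation}
\text{if two local lifts of $f_R$ differ by $v$, their divisors differ by $\mu(v)$.}
\end{equation}
To see this, note that the difference of the two divisors is a regular section of
$\OO_\Gamma(\Gamma)\otimes J$ which equals $v$ where $f$ is an embedding. As
$\OO_\Gamma(\Gamma)$ has no torsion, this section depends only on $v$, and depends on
it linearly.

The next lemma is a form of semiregularity (cf.\ \cite{Bloch-sr}).

\para{Lemma.}
{\em Let $a=h^0(C,\NN)$. Then $\DD\simeq\Spf\Lambda[[t_1,\dots,t_a]]/I$ for an ideal
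$I$ generated by $a-g$ elements.}

\medskip
\pf
The kernel and cokernel of $\mu$ have finite support, so
$\mu:H^1(C,\NN)\to H^1(\Gamma,\OO_\Gamma(\Gamma))$ is surjective. Its kernel $O$ has
dimension $h^1(\NN)-1=a-g$.

Cover $X$ by affine opens $U_i$ and lift $f_R$ to $R'$ over each $f^{-1}U_i$. The
differences $v_{ij}$ of these lifts represent the obstruction to lifting $f_R$. By (1),
the $\mu(v_{ij})$ represent the obstruction to lifting $\dv(f_R)$ to $X_{R'}$.
The latter obstruction is zero: the line bundle of $\dv(f_R)$ is the given extension
of $L$ because $H^1(X,\OO_X)=0$, and its sections lift because $H^1(X,L)=0$.
Thus $O$ is a complete obstruction space for $\DD$. The dimension of such a space
bounds the number of generators of $I$.
\qed

\para{3.3.} Flatness.

\para{Theorem.}
{\em Let $X$ be a K3 surface of finite height and $\Gamma\subset X$ an integral curve
of geometric genus $g$. For every $\fX$ as in \S 3.2, the formal scheme $\DD$ is a
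flat complete intersection of relative dimension $g$ over $\Lambda$. Every irreducible
component of the Severi variety of genus $g$ curves in $|\Gamma|$ has dimension $g$.}

\medskip
\pf
The closed fiber $\DD\otimes_\Lambda k$ is the completion at $f$ of the stack of stable
maps to $X$, which is algebraic and locally of finite type \cite{AO}. The maps near $f$
have smooth source and integral divisor. So they are the normalizations of their
images, and are determined by those images. By \S 3.1,
$\dim\DD\otimes_\Lambda k\leq g$.

Therefore the $a-g$ generators of $I$ reduce to a regular sequence in
$k[[t_1,\dots,t_a]]$. By the local criterion of flatness they form a regular sequence
with $\Lambda$-flat quotient. In particular $\DD\otimes_\Lambda k$ has dimension
exactly $g$. This holds at every point of the Severi variety, which gives the last
assertion.
\qed

\para{Corollary.}
{\em Let $\fX$ be a projective lift of $X$ to a complete discrete valuation ring
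$\Lambda$ of characteristic zero, to which $\OO_X(\Gamma)$ extends. After a finite
extension of $\Lambda$, the curve $\Gamma$ is the flat specialization of a
geometrically integral curve of geometric genus $g$ on the generic fiber of $\fX$.}

\medskip
\pf
Write $\DD=\Spf A$, and let $\pi$ be a uniformizer of $\Lambda$. The ring $A$ is
Cohen-Macaulay and $\pi$ is not a zero divisor in it. Complete $\pi$ to a system of
parameters $\pi,s_1,\dots,s_g$. Then $A/(s_1,\dots,s_g)$ is finite and flat over
$\Lambda$, so $\DD$ has a point with values in a finite extension $\Lambda'$.
By Grothendieck's existence theorem this point comes from a finite morphism
$\mathcal{C}\to\fX_{\Lambda'}$, with $\mathcal{C}$ a smooth proper curve of genus $g$.
Its divisor is flat over $\Lambda'$ with closed fiber $\Gamma$. Hence the generic fiber
of the divisor is geometrically integral, and the generic fiber of $\mathcal{C}$ is
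its normalization.
\qed

For $p$ odd, $X$ has a projective lift to which all line bundles extend \cite{LM}.
The corollary then applies to all curves on $X$ with one and the same lift.
The theorem also shows that the hypothesis of expected dimension in the regeneration
theorem (\cite{CGL}, Thm.B) always holds on K3 surfaces of finite height.

\sect{4. Group structure on $\DD$}

We keep the notation of \S 3.2. From now on $\Phi$ denotes the formal Brauer group
of $\fX$, so that
\[ \Phi(R)=H^2_{et}(X,\,1+\fm\,\OO_{X_R}). \]
It is a one-dimensional formal group over $\Lambda$ with tangent space
$H^2(X,\OO_X)$ \cite{AM}. Put
\[ \mathcal{G}=\Hom_{\ZZ_p}\big(H^1_{et}(C,\ZZ_p),\Phi\big). \]
This is a product of $s$ copies of $\Phi$, where $s$ is the $p$-rank of $C$.

\para{4.1.} The difference of two deformations.

\medskip
We work on the \'etale site of $X$. Let $\mathcal{K}_R$ be the localization of
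$\OO_{X_R}$ at the sections that are not zero divisors modulo $\fm$. Define
$\mathcal{Q}$ by the exact sequence
\begin{equation}
1\to1+\fm\,\OO_{X_R}\to1+\fm\,\mathcal{K}_R\to\mathcal{Q}\to1.
\end{equation}
Then $\mathcal{Q}$ is the sheaf of relative Cartier divisors on $X_R$ whose reduction
modulo $\fm$ is zero. It is killed by some power $p^e$.

Let $f_1,f_2\in\DD(R)$. Let $U\to X$ be \'etale and quasi-compact, and let $V$ be an
open and closed subset of $C\times_XU$. The restrictions $f_i|_V$ are finite over $U_R$,
so they have divisors as in \S 3.2, and these have the same reduction. The rule
\[ 1_V\longmapsto\dv(f_1|_V)-\dv(f_2|_V)\in\mathcal{Q}(U) \]
is additive in $V$ and compatible with restriction. It defines a homomorphism
$f_*\ZZ\to\mathcal{Q}$. This factors through $f_*(\ZZ/p^e)$, since $f_*$ is exact.
With the boundary map of (2) we obtain
\[ \Delta(f_1,f_2):\ H^1_{et}(C,\ZZ_p)\to H^1_{et}\big(X,f_*(\ZZ/p^e)\big)
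   \to H^1_{et}(X,\mathcal{Q})\to\Phi(R). \]
Thus $\Delta(f_1,f_2)\in\mathcal{G}(R)$. It is functorial in $R$, and by construction
\begin{equation}
\Delta(f_1,f_3)=\Delta(f_1,f_2)+\Delta(f_2,f_3).
\end{equation}

For $\chi\in H^1_{et}(C,\ZZ_p)$ let $\bar\chi$ be its image in $H^1(C,\OO_C)$.

\para{Lemma.}
{\em Let $R'\to R$ be a small extension with kernel $J$. Suppose that
$f_1,f_2\in\DD(R')$ agree over $R$ and differ by $v\in H^0(C,\NN)\otimes J$. Then
\[ \Delta(f_1,f_2)(\chi)=\partial\mu(\bar\chi\cup v)\ \in\
   H^2(X,\OO_X)\otimes J\subset\Phi(R'). \]}

\pf
Apply (1) over $U$ to $f_2$ and to the lift which equals $f_1$ on $V$ and $f_2$
elsewhere. We find that $f_*\ZZ\to\mathcal{Q}$ sends $1_V$ to the image of
$\mu(1_Vv)\in\OO_\Gamma(\Gamma)\otimes J$. The map $u\mapsto1+u$ sends the exact sequence
\[ 0\to\OO_X\otimes J\to\OO_X(\Gamma)\otimes J\to\OO_\Gamma(\Gamma)\otimes J\to0 \]
to the sequence (2) for $R'$. The formula follows from the naturality of boundary maps.
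\qed

\para{4.2.} Canonical coordinates.

\para{Theorem.}
{\em Suppose that $f$ is unramified and that $C$ is ordinary. Then $\DD$ is formally
smooth over $\Lambda$, and $\Delta$ makes it a torsor under
$\mathcal{G}\simeq\Phi^g$. For $\Lambda=k$ the constant deformation gives a natural
isomorphism
\[ \DD\simeq\Hom_{\ZZ_p}\big(H^1_{et}(C,\ZZ_p),\Phi\big), \]
so that $\DD$ is a $p$-divisible formal group of dimension $g$ and height $gh$.}

\medskip
\pf
As $f$ is unramified and $\omega_X$ is trivial, $\NN\simeq\omega_C$. Hence $a=g$ in
\S 3.2, and $\DD$ is formally smooth. Moreover $\partial\mu$ is an isomorphism from
$H^1(C,\NN)$ to $H^2(X,\OO_X)$. Since $C$ is ordinary, the map $\chi\mapsto\bar\chi$
identifies $H^1_{et}(C,\ZZ_p)\otimes k$ with $H^1(C,\OO_C)$. By Serre duality, the map
\begin{equation}
H^0(C,\NN)\to\Hom\big(H^1_{et}(C,\ZZ_p),H^2(X,\OO_X)\big),\qquad
v\mapsto\big(\chi\mapsto\partial\mu(\bar\chi\cup v)\big)
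\end{equation}
is therefore bijective.

Let $f_0\in\DD(R')$. We show that $\Delta(-,f_0):\DD(R')\to\mathcal{G}(R')$ is
bijective, by induction on the length of $R'$. Choose a small extension $R'\to R$
with non-zero kernel $J$. The maps $\DD(R')\to\DD(R)$ and
$\mathcal{G}(R')\to\mathcal{G}(R)$ are surjective. Their fibers are torsors under the
source and the target of (4), tensored with $J$. By (3) and the lemma,
$\Delta(-,f_0)$ is equivariant with respect to (4). So it is bijective on fibers, and
the induction hypothesis for $R$ completes the step.

For $\gamma\in\mathcal{G}(R')$, define $f_0+\gamma$ to be the unique $f_1$ with
$\Delta(f_1,f_0)=\gamma$. By (3) this is a simply transitive group action, and it is
functorial in $R'$.
\qed

\sect{5. Remarks}

\para{5.1.}
The hypotheses cannot be dropped. A supersingular K3 surface has $\CH_0=\QQ$
\cite{Fakhruddin}, so parts (a) and (b) of the theorem in \S 2.3 fail for it.
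The theorem in \S 3.1 fails with $g=0$ when the Artin invariant is at most nine
\cite{Zou}. We do not know whether it fails for the general surface of Artin invariant
ten in odd characteristic. Our method says nothing there, because $T(X)=0$.

\para{5.2.}
Over the complex numbers, the Severi variety has local coordinates obtained by
integrating the holomorphic two-form over the tubes swept out by $g$ loops on the
moving curve. These are the action variables of the associated integrable system.
Section 4 gives their $p$-adic counterpart. The loops are replaced by
$H^1_{et}(C,\ZZ_p)$, and the additive group by $\Phi$.

\para{5.3.}
The map $\DD\to\mathcal{G}$ over $k$ is defined for every integral curve $\Gamma$.
When $C$ is ordinary and $f$ is ramified, its source and target both have dimension
$g$ by \S 3.3. We have not determined whether the map is finite in this case.

\begin{thebibliography}{MMM}

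\bibitem[AO]{AO} D. Abramovich and F. Oort,
Stable maps and Hurwitz schemes in mixed characteristics.
{\em Contemp. Math.} 276 (2001), 89-100.

\bibitem[AC]{AC} E. Arbarello and M. Cornalba,
Footnotes to a paper of Beniamino Segre.
{\em Math. Ann.} 256 (1981), 341-362.

\bibitem[A]{Artin} M. Artin, Supersingular K3 surfaces.
{\em Ann. Sci. \'Ecole Norm. Sup.} (4) 7 (1974), 543-567.

\bibitem[AM]{AM} M. Artin and B. Mazur,
Formal groups arising from algebraic varieties.
{\em Ann. Sci. \'Ecole Norm. Sup.} (4) 10 (1977), 87-131.

\bibitem[B1]{Bloch-sr} S. Bloch, Semi-regularity and de Rham cohomology.
{\em Invent. Math.} 17 (1972), 51-66.

\bibitem[B2]{Bloch} S. Bloch, {\em Lectures on algebraic cycles}.
Second edition, Cambridge University Press, 2010.

\bibitem[BS]{BS} S. Bloch and V. Srinivas,
Remarks on correspondences and algebraic cycles.
{\em Amer. J. Math.} 105 (1983), 1235-1253.

\bibitem[Bo]{Bogomolov} F. Bogomolov,
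On the cohomology ring of a simple hyper-K\"ahler manifold (on the results of Verbitsky).
{\em Geom. Funct. Anal.} 6 (1996), 612-618.

\bibitem[CGL]{CGL} X. Chen, F. Gounelas and C. Liedtke, Curves on K3 surfaces.
{\em Duke Math. J.} 171 (2022), 3283-3362. arXiv:1907.01207.

\bibitem[C]{Crew} R. Crew, Specialization of crystalline cohomology.
{\em Duke Math. J.} 53 (1986), 749-757.

\bibitem[dJ]{dJ} A. J. de Jong, Smoothness, semi-stability and alterations.
{\em Publ. Math. IH\'ES} 83 (1996), 51-93.

\bibitem[F]{Fakhruddin} N. Fakhruddin, On the Chow groups of supersingular varieties.
{\em Canad. Math. Bull.} 45 (2002), 204-212.

\bibitem[FL]{FL} L. Fu and Z. Li, Supersingular irreducible symplectic varieties.
arXiv:1808.05851.

\bibitem[GHJ]{GHJ} M. Gross, D. Huybrechts and D. Joyce,
{\em Calabi-Yau manifolds and related geometries}. Springer, 2003.

\bibitem[KM]{KM} N. Katz and W. Messing,
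Some consequences of the Riemann hypothesis for varieties over finite fields.
{\em Invent. Math.} 23 (1974), 73-77.

\bibitem[LM]{LM} M. Lieblich and D. Maulik,
A note on the cone conjecture for K3 surfaces in positive characteristic.
{\em Math. Res. Lett.} 25 (2018), 1879-1891.

\bibitem[M]{Mumford} D. Mumford, Rational equivalence of 0-cycles on surfaces.
{\em J. Math. Kyoto Univ.} 9 (1969), 195-204.

\bibitem[N]{Ngo} B. C. Ng\^o, Le lemme fondamental pour les alg\`ebres de Lie.
{\em Publ. Math. IH\'ES} 111 (2010), 1-169.

\bibitem[NO]{NO} N. O. Nygaard and A. Ogus,
Tate's conjecture for K3 surfaces of finite height.
{\em Ann. of Math.} 122 (1985), 461-507.

\bibitem[R]{Roitman} A. A. Roitman, Rational equivalence of zero-cycles.
{\em Math. USSR Sb.} 18 (1972), 571-588.

\bibitem[S]{Shioda} T. Shioda, An example of unirational surfaces in characteristic $p$.
{\em Math. Ann.} 211 (1974), 233-236.

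\bibitem[V]{Voisin} C. Voisin,
Remarks and questions on coisotropic subvarieties and 0-cycles of hyper-K\"ahler varieties.
{\em K3 surfaces and their moduli}, Progr. Math. 315, pp. 365-399, 2016.

\bibitem[Y]{Yu} J.-D. Yu,
Local structure of the moduli space of K3 surfaces over finite characteristic.
Preprint, arXiv, April 2007.

\bibitem[Z]{Zou} H. Zou,
Rational multisections and unirationality of supersingular K3 surfaces.
arXiv:2611.26115.

\end{thebibliography}
\end{document}
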